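\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hl}{\mathcal H^{\mathrm{lab}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Top-weight cohomology of strata]{The top-weight cohomology of strata of abelian differentials grows superexponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every non-hyperelliptic component of a stratum $\cH(\kappa)$ of abelian differentials of large genus has a great deal of rational cohomology in the degree equal to its complex dimension. The top-weight part of this group grows faster than every exponential function of the genus, uniformly in $\kappa$, and at least factorially for the minimal and principal strata. The classes are explicit. They are dual to closed cells of horizontally periodic surfaces, and we tell them apart by taking iterated residues at infinity.
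\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rational cohomology of the moduli space $\mathcal M_g$ is small and tautological in low degrees, and large in high degrees. Harer \cite{harer} located the top of the range by showing that the virtual cohomological dimension is $4g-5$. Chan, Galatius and Payne \cite{cgp} proved that $H^{4g-6}(\mathcal M_g;\Q)$ grows at least exponentially. Their classes have top weight in the sense of mixed Hodge theory, so they come from the combinatorics of the boundary of $\mathcal M_g$. Borinsky \cite{borinsky} later showed that the top-weight cohomology, summed over all degrees, grows superexponentially.

Let $\kappa=(m_1,\dots,m_n)$ be a partition of $2g-2$, and let $\cH(\kappa)$ be the stratum of abelian differentials with unlabelled zeros of orders $\kappa$. Its complex dimension is
\[
N=2g+n-1 .
\]
The components of $\cH(\kappa)$ were classified in \cite{kz}, and its orbifold Euler characteristic is given by a recursion in \cite{cmz}. Zykoski \cite{zykoski} built a finite simplicial complex $\mathcal I(\kappa)$ homotopy equivalent to $\cH(\kappa)$, with the results of Harer and Chan--Galatius--Payne as his model, and pointed out how little was known about individual cohomology groups of strata. Progress since then has mostly concerned low degrees. Tosteson \cite{tosteson} and Chen--Larson \cite{chen-larson} computed the rational cohomology in a stable range when most zeros are simple. Chen, Devkota, Grushevsky and M\"oller \cite{cdgm} constructed non-tautological classes in degree two on meromorphic strata, and showed that $H^2$ of a holomorphic stratum has no part of weight four. In another direction, Chen, Huang, Qiu and Yu \cite{chqy} showed that principal strata are not aspherical.

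We prove an analogue of the theorem of Chan, Galatius and Payne for all strata. If $\cC$ is a union of components of $\cH(\kappa)$, the weights in its cohomology are at most $2N$, and weight $2N$ cannot occur below degree $N$. We write
\[
t(\cC)\coloneqq\dim\Gr^W_{2N}H^N(\cC;\Q).
\]
This number vanishes for hyperelliptic components (Lemma \ref{projectivize}).

\begin{thm}\label{main}
For every $A>0$ there is a $g_0$ with the following property. If $g\geq g_0$, if $\kappa$ is any partition of $2g-2$, and if $\cC$ is any non-hyperelliptic component of $\cH(\kappa)$, then
\[
\dim H^{2g+n-1}(\cC;\Q)\geq t(\cC)\geq A^g .
\]
\end{thm}

The bounds behind Theorem \ref{main} are Propositions \ref{many} and \ref{large}. For the two extreme partitions they take the following form.

\begin{thm}\label{extremes}\leavevmode
\begin{enumerate}
\item For $g\geq8$ we have $t(\cH(2g-2))\geq (g-1)!/7!$. For $g\geq9$, each of the two non-hyperelliptic components $\cC$ satisfies $t(\cC)\geq\lfloor (g-2)/2\rfloor\,(g-2)!/7!$.
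\item The number $t(\cH(1^{2g-2}))$ is at least the number of isomorphism classes of $2$-connected simple cubic graphs on $2g-2$ vertices with no nontrivial automorphism. In particular, it exceeds $g!$ for large $g$.
\end{enumerate}
\end{thm}

\begin{cor}\label{complexes}
The same lower bounds hold for the dimension of $H^{N-1}(\mathbb P\cC;\Q)$, and for the rank of the reduced homology of the boundary complex of $\mathbb P\cC$ in its top degree $N-2$. They also bound from below the $N$th Betti number of $\mathcal I(\kappa)$, and hence the number of $N$-cells in any CW model of $\cH(\kappa)$.
\end{cor}

We prove lower bounds only. We do not determine $t(\cC)$, and we make no claim about other degrees.

\subsubsection*{Overview of the main argument}
Fix the combinatorics of a decomposition into $g+n-1$ horizontal cylinders, which is the largest possible number. Let the lengths and heights vary, but require a chosen saddle connection across each cylinder to stay vertical. The result is a cell of real dimension $N$ in $\cH(\kappa)$. It is closed, because any parameter that tends to zero shrinks a saddle connection. It therefore defines a class in $H^N(\cH(\kappa);\Q)$.

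These classes often vanish. For tori with one marked point, the cell projects to the imaginary axis in the upper half-plane. One end of the axis is approached through a long horizontal cylinder and the other through a long vertical cylinder, and the two ends cancel at the cusp. Our task is to choose cells for which nothing of this kind happens.

We do so by computing residues along three kinds of boundary strata. The first residue makes all the cylinders infinitely long. If every cylinder joins two different zeros, this residue remembers the graph formed by the cylinders and the zeros. When $n$ is large there are superexponentially many such graphs. The second residue shrinks a handle at a zero of order $m$. It remembers an angle, which takes $\lfloor m/2\rfloor$ values, and so a zero of large order contributes factorially many classes. When $n$ is very small, however, removing handles leads to a stratum with no top-weight cohomology. The third residue, which splits one zero into two, gets around this. We apply it twice to an explicit cell, which for the minimal stratum has genus eight.

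Cylinder diagrams and the bubbling of handles are due to Kontsevich and Zorich \cite{kz}. The degenerations that we use appear in the work of Eskin, Masur and Zorich \cite{emz}, and we take residues in the compactification of Bainbridge, Chen, Gendron, Grushevsky and M\"oller \cite{bcggm}. Detecting a real cell by a flag of its faces is a classical device in the theory of hyperplane arrangements.

\subsubsection*{Outline of the paper}
Section \ref{cells} defines the cells, and Section \ref{residues} computes their residues. Section \ref{many section} treats strata with many zeros. Section \ref{large section} treats strata with a zero of large order and completes the proofs.

\section{Cylinder cells}\label{cells}

Homology and cohomology have rational coefficients, so we do not distinguish a stack from its coarse space. In Sections \ref{cells} and \ref{residues} we allow zeros of order $0$, that is, marked points. We write $\Hl(\kappa)$ for the stratum with labelled zeros $z_1,\dots,z_n$. Thus $\cH(\kappa)=\Hl(\kappa)/S_\kappa$, where $S_\kappa$ permutes zeros of equal order. The symbol $\doteq$ means equality up to a nonzero rational factor.

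\subsection{Top weight}
For a complex variety $U$, let
\[
B_j(U)\coloneqq\Gr^W_0H_j^{\mathrm{BM}}(U)
\]
be the weight zero quotient of Borel--Moore homology. It is dual to $W_0H^j_c(U)$. Restriction to a Zariski open set, proper pushforward, and the boundary map attached to a closed subvariety are morphisms of mixed Hodge structures \cite{ps}, so they act on these groups. If $U$ is a smooth orbifold of dimension $N$, Poincar\'e duality identifies $B_N(U)$ with $\Gr^W_{2N}H^N(U)$. Hence $t(\cC)=\dim B_N(\cC)$. A proper map from an oriented $j$-manifold to $U$ defines an element of $B_j(U)$.

\begin{lem}\label{projectivize}
For every component $\cC$ of $\cH(\kappa)$ we have $B_N(\cC)\cong B_{N-1}(\mathbb P\cC)$. If $\cC$ is hyperelliptic, this group is zero.
\end{lem}

\begin{proof}
The space $\cC$ is the complement of the zero section in a line bundle $L$ over $\mathbb P\cC$. The groups $H_c^j(L)=H_c^{j-2}(\mathbb P\cC)(-1)$ have no part of weight zero, so the long exact sequence gives the first claim. If $\cC$ is hyperelliptic, the coarse space of $\mathbb P\cC$ is the space of unordered configurations of $2g+1$ or $2g+2$ points in $\C$, modulo affine maps. This space has the rational cohomology of a point \cite{arnold}.
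\end{proof}

\subsection{Diagrams}
A \emph{corner} of a plane tree is a sector at a vertex between two consecutive edges; a leaf has one corner. Walking around the tree puts the corners in a cyclic order, called the \emph{contour}. The \emph{distance} between two corners is the least number of steps between them along the contour.

\begin{defn}
A \emph{diagram} $D$ of type $\kappa$ consists of the following data.
\begin{enumerate}
\item Plane trees $T_1,\dots,T_n$, where $T_i$ has $m_i+1$ edges. The vertices are colored black and white, and adjacent vertices have different colors.
\item A perfect matching between the black vertices and the white vertices.
\item A marked corner at each vertex.
\end{enumerate}
There are $k=g+n-1$ matched pairs. Let $\Lambda(D)$ be the directed graph with one node for each matched pair and one arrow for each edge of each tree, pointing from the pair containing its white end to the pair containing its black end. We require $\Lambda(D)$ to be strongly connected.

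The \emph{dual graph} $\Gamma(D)$ has vertex set $\{1,\dots,n\}$. It has one edge for each matched pair, joining the trees that contain the two members of the pair.
\end{defn}

Let $P(D)$ be the set of positive circulations on $\Lambda(D)$. These are the assignments of positive lengths to the edges of the trees for which matched vertices have the same total incident length. Since $\Lambda(D)$ is strongly connected, $P(D)$ is a nonempty open convex cone of dimension $(2g-2+n)-k+1=g$.

Given lengths in $P(D)$ and heights in $\R_{>0}^k$, we build a translation surface. For each matched pair take a horizontal cylinder of the given height. Divide its bottom boundary into segments according to the edges around the black vertex, and its top boundary according to the edges around the white vertex, using the boundary orientation in both cases. The division points correspond to corners. Choose the twist so that the two marked corners are joined by a vertical segment, which we call the \emph{spine} of the cylinder. Finally glue the two segments that belong to each edge.

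The $2m_i+2$ corners of $T_i$ become a single point $z_i$. They appear around $z_i$ in the order of the contour, each with angle $\pi$. So $z_i$ is a zero of order $m_i$, and the edges of $T_i$ are the horizontal saddle connections at $z_i$. An edge that separates $T_i$ into trees with $a$ and $b$ edges is a loop with angles $(2a+1)\pi$ and $(2b+1)\pi$ on its two sides. A spine whose ends are corners of $T_i$ at distance $d$ is a loop whose smaller angle is $d\pi$.

\begin{defn}
The \emph{cell} of $D$ is the resulting map $P(D)\times\R_{>0}^k\to\Hl(\kappa)$. Its domain has dimension $g+k=N$.
\end{defn}

\begin{lem}\label{basic}
The cell of $D$ is a proper map. On every surface in its image, at least one of the shortest saddle connections is an edge or a spine.
\end{lem}

\begin{proof}
Every parameter is the length of an edge or of a spine. On a compact subset of the stratum, lengths of saddle connections are bounded below and the area is bounded above. Hence all parameters are bounded above and below, which proves properness. A saddle connection that is not an edge crosses some horizontal cylinder, so it is at least as long as the spine of that cylinder.
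\end{proof}

We write $[D]\in B_N(\Hl(\kappa))$ for the class of the cell. It is defined up to sign.

\subsection{Handles}
We call $D$ \emph{clean} if no edge joins two matched vertices. A \emph{handle at $z_i$} in a clean diagram is a matched pair of leaves of $T_i$. It has \emph{type} $s\geq1$ if its two corners are at distance $2s+1$. On the surface, a handle of type $s$ is a cylinder bounded by two loops at $z_i$, and the two sectors between these loops have angles $2\pi s$ and $2\pi(m_i-s)$.

When we delete edges from a diagram, corners merge, and we keep the induced marks. When we attach an edge inside a marked corner, we mark either of the two new corners.

\begin{lem}[Bubbling]\label{bubble}
Let $D$ be clean, with at most one handle at $z_i$, and let $1\leq s\leq\lfloor m_i/2\rfloor+1$. Then a matched pair of leaves can be attached to $T_i$ so that the new diagram is clean and has exactly one handle at $z_i$, namely the new pair, and this handle has type $s$. The order of $z_i$ increases by $2$.
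\end{lem}

\begin{proof}
Choose a corner of $T_i$. If there is a handle at $z_i$, choose the corner of one of its leaves. Choose a second corner $2s-1$ steps further along the contour; it has the opposite color. Attach a leaf in each of these corners and match the two new leaves. The old handle, if there was one, is no longer a handle. Since $2s-1\leq m_i+1$, the new leaves are at distance $2s+1$. The graph $\Lambda(D)$ gains a node with one incoming and one outgoing arrow, so it stays strongly connected.
\end{proof}

Recall from \cite{kz} that for $g\geq4$ the stratum $\cH(\kappa)$ has exactly one non-hyperelliptic component if some $m_i$ is odd. If every $m_i$ is even it has two, distinguished by the parity of the spin structure. By \cite[Lemma 11]{kz}, bubbling a handle of type $s$ changes this parity by $s+1$.

\section{Residues of cylinder cells}\label{residues}

Let $\overline{\Hl}(\kappa)$ be the unprojectivized moduli space of multi-scale differentials \cite{bcggm}. It is a smooth Deligne--Mumford stack containing $\Hl(\kappa)$ as the complement of a normal crossing divisor. Its boundary strata are indexed by enhanced level graphs. Through a boundary point there is one branch of the divisor for each horizontal node and one for each level below the top.

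We use the following description of nearby flat surfaces; see \cite{bcggm}, and \cite{chen-chen} for the comparison with \cite{emz}. When smooth surfaces converge to a boundary point, they converge away from the nodes to the flat structure of the top level, and after rescaling to that of each lower level. The size of each lower level tends to zero. Each horizontal node is the limit of a flat cylinder whose modulus tends to infinity.

Let $Z$ be a union of components of a boundary stratum of codimension $r$, and suppose that the $r$ branches along $Z$ can be numbered consistently. The Poincar\'e residue is a morphism of mixed Hodge structures $H^N(\Hl(\kappa))\to H^{N-r}(Z)(-r)$; see \cite{deligne}. It induces
\[
\Res_Z:B_N(\Hl(\kappa))\to B_{N-r}(Z).
\]
In Borel--Moore homology it is computed in an arbitrarily small neighborhood of $Z$, by applying the boundary maps for the $r$ branches one after another.

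\begin{lem}\label{corner}
Let $f:C\to\Hl(\kappa)$ be a proper map from an oriented $N$-manifold.
\begin{enumerate}
\item If the closure of $f(C)$ misses $Z$, then $\Res_Z[f]=0$.
\item Suppose that an open subset of $C$ is identified with $C_0\times(0,1)^r$, and that $f$ extends continuously to $C_0\times[0,1)^r$, with $C_0\times\{0\}$ mapping to $Z$ and with $\{t_j=0\}$ the preimage of the $j$th branch near $C_0\times\{0\}$. Suppose also that every sequence in $C$ whose image converges to a point of $Z$ has a subsequence converging to a point of $C_0\times\{0\}$. Then $\Res_Z[f]\doteq[f|_{C_0\times\{0\}}]$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim holds because the residue is local. In the second, the last hypothesis says that over a small neighborhood of $Z$ the extended map is proper and accounts for all of $f$. Boundary maps commute with proper pushforward, and the iterated boundary of $C_0\times(0,1)^r$ is $\pm C_0$.
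\end{proof}

In each application below, the continuous extension is given by setting a length equal to $0$ or a modulus equal to $\infty$. This visibly gives a limit as a pointed stable differential. Only finitely many multi-scale differentials lie over each such limit, so the extension is also continuous as a map to $\overline{\Hl}(\kappa)$.

\subsection{Shrinking a handle}
Suppose $m_i\geq2$. Consider the boundary stratum of codimension two whose top level is a smooth curve of genus $g-1$, and whose bottom level is a rational curve that contains $z_i$, has one horizontal self-node, and meets the top level once. The bottom level has exactly two saddle connections. They are loops at $z_i$ bounding the two half-infinite cylinders, and the angles between them are $2\pi s$ and $2\pi(m_i-s)$ for some $1\leq s\leq m_i/2$. Let $Z_{i,s}$ be the part of the stratum with a given value of $s$.

Let $\kappa'$ be obtained from $\kappa$ by lowering $m_i$ by $2$. Taking the top level, with the node labelled $z_i$, gives a finite map $Z_{i,s}\to\Hl(\kappa')$. We compose $\Res_{Z_{i,s}}$ with the pushforward to obtain
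\[
\rho_{i,s}:B_N(\Hl(\kappa))\to B_{N-2}(\Hl(\kappa')).
\]

\begin{prop}\label{handle residue}
Let $D$ be clean. If $D$ has no handle of type $s$ at $z_i$, then $\rho_{i,s}[D]=0$. If it has exactly one, and deleting it leaves a diagram $D'$, then $\rho_{i,s}[D]\doteq[D']$.
\end{prop}

\begin{proof}
Consider a sequence of surfaces in the cell of $D$ that converges to a point of $Z_{i,s}$. Eventually each contains a cylinder $K$ of large modulus whose two boundary loops are strictly shorter than all other saddle connections. By Lemma \ref{basic}, one of these loops is an edge or a spine.

Suppose it is the spine of a horizontal cylinder $K'$. Then the vertical leaves of $K$ next to this spine cross $K'$ once and close up. So some edge lies on both the top and the bottom of $K'$, which is impossible because $D$ is clean. Hence $K$ is horizontal, and it is a handle of type $s$ at $z_i$. This proves the first claim.

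Now suppose that there is exactly one such handle. Along the sequence its circumference tends to $0$ and its modulus tends to $\infty$. The other edges and spines do not enter $K$, so their lengths are bounded below. They are also bounded above, because the area outside $K$ is bounded. A subsequence of these parameters therefore converges to a point of the cell of $D'$. Thus Lemma \ref{corner} applies, with $C_0$ the domain of the cell of $D'$ and with $t_1,t_2$ measuring the circumference and the inverse modulus of the handle.
\end{proof}

\subsection{Splitting a zero}
Write $m_i=a+b$ with $1\leq a<b$. Consider the open boundary divisor whose top level is a smooth connected curve of genus $g-1$, and whose bottom level is a rational curve that contains $z_i$ and meets the top level at two nodes, where the top differential has orders $a-1$ and $b-1$. The bottom level has exactly one saddle connection, a loop with angles $(2a+1)\pi$ and $(2b+1)\pi$.

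Let $\kappa'$ be obtained by replacing $m_i$ with the two entries $a-1$ and $b-1$. Since $a\neq b$, the two nodes can be told apart, and the top level defines a finite map from the divisor to $\Hl(\kappa')$. As before we obtain
\[
\sigma_{i,a}:B_N(\Hl(\kappa))\to B_{N-1}(\Hl(\kappa')).
\]

\begin{prop}\label{split residue}
Suppose that exactly one edge $e$ of $T_i$ separates it into trees with $a$ and $b$ edges, and that deleting $e$ leaves a diagram $D'$. Suppose also that no spine of $D$ joins two corners of $T_i$ at distance $2a+1$. Then $\sigma_{i,a}[D]\doteq[D']$.
\end{prop}

\begin{proof}
Along a sequence in the cell that converges to the divisor, exactly one saddle connection shrinks, and all others have length bounded below. The shrinking one is a loop at $z_i$ with angles $(2a+1)\pi$ and $(2b+1)\pi$. By Lemma \ref{basic} it is an edge or a spine, so by hypothesis it is $e$. The area is bounded, so the remaining parameters are bounded above as well as below. A subsequence therefore converges to a point of the open facet on which $e$ has length zero. This facet is the domain of the cell of $D'$, and Lemma \ref{corner} applies.
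\end{proof}

\subsection{Stretching every cylinder}
Let $\Gamma$ be a connected simple graph on $\{1,\dots,n\}$ in which the vertex $i$ has degree $m_i+2$. Let $Z_\Gamma$ be the boundary stratum of one-level differentials with dual graph $\Gamma$, whose $i$th component is rational and contains $z_i$. It has codimension $k$ and dimension $g$. Because $\Gamma$ is simple and its vertices are labelled, the branches along $Z_\Gamma$ are consistently numbered by the edges of $\Gamma$. We write $\rho_\Gamma=\Res_{Z_\Gamma}$.

\begin{prop}\label{graph residue}
Suppose that $\Gamma(D)$ is simple and $2$-connected. Then $\rho_\Gamma[D]\neq0$ if and only if $\Gamma=\Gamma(D)$.
\end{prop}

\begin{proof}
A surface near $Z_\Gamma$ contains $k$ disjoint cylinders of modulus greater than $1$, which we call \emph{long}. Every saddle connection between distinct zeros crosses a long cylinder. We claim that if the surface lies in the cell of $D$, then every long cylinder is horizontal.

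If not, let $K$ be a non-horizontal long cylinder of least circumference. Its core curve crosses a horizontal cylinder $K'$, so the circumference of $K$ is at least the length of the spine of $K'$. This spine joins distinct zeros, since $\Gamma(D)$ has no loops. It therefore crosses a long cylinder $K''$, and so it is longer than the circumference of $K''$. By the choice of $K$, the cylinder $K''$ is horizontal. The interior of the spine lies in $K'$, so $K''=K'$. Now $K$ and $K''$ are distinct long cylinders that intersect, a contradiction.

It follows that the long cylinders are exactly the $k$ horizontal cylinders. If $\Gamma\neq\Gamma(D)$, then $\rho_\Gamma[D]=0$ by Lemma \ref{corner}. Suppose that $\Gamma=\Gamma(D)$. Along a sequence in the cell converging to $Z_\Gamma$, all heights tend to infinity, while the edge lengths stay bounded above and below. By Lemma \ref{corner}, $\rho_\Gamma[D]$ is a nonzero multiple of the class of the map $P(D)\to Z_\Gamma$ obtained by making all cylinders infinite. It remains to show that this class is nonzero.

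The periods around the nodes define a map $Z_\Gamma\to V=H_1(\Gamma;\C)$, where we view $V$ as the space of complex circulations on $\Gamma$. For each vertex of $\Gamma$ and each nonempty proper subset of the edges at that vertex, the total flow out along those edges is a linear functional on $V$. It is nonzero because $\Gamma$ is $2$-connected. Let $\mathscr A$ be the arrangement of the kernels of these functionals, and let $V^\circ$ be its complement.

For genus zero differentials with a single zero, the residue map is a finite covering over the locus where no nonempty proper subset of the residues sums to zero \cite{gendron-tahar}. Applying this to each component, we see that $Z_\Gamma\to V$ is finite over $V^\circ$. We may therefore restrict our class to the preimage of $V^\circ$ and push it forward to $B_g(V^\circ)$.

The length of an edge of $T_i$ is the signed sum of the circumferences at the vertices on one side of it. So $P(D)$ is identified with an open convex cone $P\subset H_1(\Gamma;\R)$ whose facets lie in hyperplanes of $\mathscr A$. Its closure contains no line, since circumferences are positive on $P$. The pushed-forward class is $[P\cap V^\circ]$.

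Choose a flag of faces $\overline P=F_g\supset F_{g-1}\supset\dots\supset F_0=\{0\}$. Let $L_j$ be the complex span of $F_j$, which is an intersection of hyperplanes of $\mathscr A$. Let $L_j^\circ$ be the complement in $L_j$ of the hyperplanes that do not contain it. Then $L_{j-1}^\circ$ is open in $L_j\smallsetminus L_j^\circ$. The boundary map $B_j(L_j^\circ)\to B_{j-1}(L_{j-1}^\circ)$ sends $[F_j\cap L_j^\circ]$ to $\pm[F_{j-1}\cap L_{j-1}^\circ]$, because $F_j$ lies on one side of $F_{j-1}$. After $g$ steps we reach a generator of $B_0(\{0\})=\Q$. Hence the class is nonzero.
\end{proof}

\begin{rem}
When $g=1$ and $n\geq3$, the graphs in question are the $(n-1)!/2$ cycles through $n$ labelled vertices. Proposition \ref{graph residue} then recovers the known number of top-weight classes of $\mathcal M_{1,n}$.
\end{rem}

\section{Strata with many zeros}\label{many section}

We first show that every suitable graph is the dual graph of a diagram, and that we can control the spin parity. We orient each edge of $\Gamma(D)$ away from the tree containing the black member of the pair.

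\begin{lem}\label{core}
Let $\Gamma$ be a $2$-connected simple graph with a strongly connected orientation. Then there is a diagram with oriented dual graph $\Gamma$. It is clean and has no handles. The plane structures of its trees and its marked corners may be chosen arbitrarily.
\end{lem}

\begin{proof}
Choose a positive circulation on $\Gamma$ that avoids the arrangement $\mathscr A$ above. At a vertex $i$ with total outflow $w$, subdivide the interval $[0,w]$ in two ways: into subintervals whose lengths are the outgoing flows, and into subintervals whose lengths are the incoming flows. The two subdivisions share no interior endpoint. Let $T_i$ have a black vertex for each outgoing subinterval, a white vertex for each incoming one, and an edge for each overlap. This is a tree, and the lengths of the overlaps form a positive circulation on $\Lambda(D)$. Since $\Lambda(D)$ is connected, it is strongly connected. Matched vertices lie in different trees, which gives the remaining claims.
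\end{proof}

\begin{lem}\label{parity}
Suppose that all $m_i$ are even and that $T_1$ is a star with three edges. Reversing the cyclic order at the center of the star changes the spin parity of the cell.
\end{lem}

\begin{proof}
Let $X$ and $X^*$ be surfaces in the two cells with the same lengths and heights. Recall from \cite{kz} that the parity is the Arf invariant of the quadratic form $q$ on $H_1(X;\mathbb F_2)$ given on simple closed curves by $q(\gamma)=\operatorname{ind}(\gamma)+1$, where $\operatorname{ind}$ is the winding number.

Let $Y\subset X$ be the four-holed sphere containing $z_1$ that is bounded by core curves $c_0,\dots,c_3$ of the adjacent cylinders, with $c_0$ corresponding to the center of the star. Let $\gamma_j\subset Y$ be a vertical arc from $c_0$ to $c_j$ crossing the $j$th edge. Define $Y^*$ and $\gamma_j^*$ in the same way. The complements of $Y$ and $Y^*$ are identified, up to twists in the cylinders.

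The three arcs leave $c_0$ in opposite cyclic orders on the two surfaces. So this identification extends to a homeomorphism $f:X\to X^*$ that takes $\gamma_1$ and $\gamma_2$ to $\gamma_1^*$ and $\gamma_2^*$, and takes $\gamma_3$ to the arc obtained by pushing $\gamma_3^*$ across the boundary component $c_2$. Here we let endpoints slide along $\partial Y^*$. Pushing an arc across $c_2$ changes its winding number by $\pm1$, because $c_2$ has winding number $0$. Pushing it across $z_1$ changes its winding number by $\pm2$.

The difference of the two spin structures is therefore the class in $H^1(Y,\partial Y;\mathbb F_2)$ with values $0,0,1$ on $\gamma_1,\gamma_2,\gamma_3$. That is, $q^*(f_*x)=q(x)+x\cdot c_3$. The Arf invariants differ by $q(c_3)=1$.
\end{proof}

From now on the entries of $\kappa$ are positive. Set $k_i=\lfloor m_i/2\rfloor$. Let $\mathscr G(\kappa)$ be the set of $3$-connected simple graphs on $\{1,\dots,n\}$ that have no nontrivial automorphism as abstract graphs, and in which $i$ has degree $3$ if $m_i$ is odd and degree $4$ if $m_i$ is even.

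\begin{prop}\label{many}
Let $g\geq4$. Every non-hyperelliptic component $\cC$ of $\cH(\kappa)$ satisfies
\[
t(\cC)\geq\frac{|\mathscr G(\kappa)|}{|S_\kappa|}\prod_{i=1}^nk_i!\,.
\]
\end{prop}

\begin{proof}
Let $\Gamma\in\mathscr G(\kappa)$. It has a strongly connected orientation because it is connected and has no bridge. Lemma \ref{core} gives a diagram with dual graph $\Gamma$ whose zeros have orders $1$ and $2$. Apply Lemma \ref{bubble} repeatedly at each $z_i$ until it has order $m_i$. The sequence of types at $z_i$ can be chosen in $k_i!$ ways. Let $\mathscr I$ be the set of pairs $\alpha$ consisting of a graph in $\mathscr G(\kappa)$ and a choice of these $n$ sequences, and let $D_\alpha$ be a diagram built from $\alpha$ in this way.

Suppose that every $m_i$ is even. Then $\Gamma$ is $4$-regular, and we can give $D_\alpha$ either parity, as follows. Every edge cut of $\Gamma$ has even size, hence size at least $4$. So an Eulerian orientation remains strongly connected after one edge is reversed. With the resulting orientation, the tree at an endpoint of that edge is a star, and Lemma \ref{parity} applies. The bubbling changes the parity by an amount that depends only on the types. We choose every $D_\alpha$ to have the parity of $\cC$.

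For $\alpha\in\mathscr I$, let $\rho_\alpha$ be the following composition. First apply the maps $\rho_{i,s}$ for each $i$, taking the types prescribed by $\alpha$ in reverse order. Then apply $\rho_\Gamma$ for the graph of $\alpha$. When this is applied to $[D_\beta]$, the current diagram has exactly one handle at the zero being reduced at each step. So Propositions \ref{handle residue} and \ref{graph residue} give
\begin{equation}\label{diagonal}
\rho_\alpha[D_\beta]\neq0\iff\alpha=\beta .
\end{equation}
This holds for every diagram built from $\beta$, whatever choices were made.

The group $S_\kappa$ acts freely on $\mathscr I$, because the graphs have no automorphisms. For $\pi\in S_\kappa$, the relabelled diagram $\pi D_\beta$ is a diagram built from $\pi\beta$. By \eqref{diagonal}, the classes $\sum_{\pi}\pi_*[D_\beta]$ are linearly independent as $\beta$ runs over representatives of the orbits. These classes are the pullbacks of the images of the $[D_\beta]$ in $B_N(\cH(\kappa))$, so those images are independent too. Each is supported on one component. By Lemma \ref{projectivize} this component is not hyperelliptic, so it is $\cC$.
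\end{proof}

We use the following results on random graphs. Consider simple graphs on $\{1,\dots,n\}$ with prescribed degrees $d_i\in\{3,4\}$ and $E=\frac12\sum d_i$ edges, and let $n\to\infty$. The number of these graphs is within a bounded factor of
\begin{equation}\label{count}
\frac{(2E)!}{E!\,2^E\prod_id_i!}
\end{equation}
by \cite{bender-canfield}. A proportion tending to $1$ are $3$-connected \cite{wormald} and have no nontrivial automorphism \cite{bollobas,mckay-wormald}. Since $E\geq3n/2$ and $|S_\kappa|\leq n!$, Stirling's formula gives the following.

\begin{cor}\label{many cor}
There are absolute constants $n_0$ and $c>0$ such that, if $n\geq n_0$, every non-hyperelliptic component $\cC$ of $\cH(\kappa)$ satisfies
\[
t(\cC)\geq c^n\,n^{n/2}\prod_{i=1}^nk_i!\,.
\]
\end{cor}

\section{Strata with a zero of large order}\label{large section}

When $n$ is small there may be no suitable graph on $n$ vertices. We get around this by assembling the zero $z_1$ from three vertices $A$, $B$, $C$ of a larger graph.

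\subsection{The graph}
Let $\Gamma_\kappa$ have the vertices $A,B,C,z_2,\dots,z_n$, and the following edges. If $m_1$ is even, list the zeros of odd order as $X_1,\dots,X_j,Y_1,\dots,Y_j$. If $m_1$ is odd, list the other zeros of odd order as $X_1,\dots,X_j,Y_1,\dots,Y_j,W$. Take the directed cycle
\[
C\to X_1\to\dots\to X_j\to A\to\cdots\to B\to Y_j\to\dots\to Y_1\to C,
\]
where the remaining vertices, including $W$, are placed between $A$ and $B$. Add the edges $X_l\to Y_l$ for $1\leq l\leq j$, and add $C\to W$ if $m_1$ is odd. When $n=1$ the graph is the triangle $C\to A\to B\to C$.

\begin{lem}\label{rigid}
The graph $\Gamma_\kappa$ is simple, $2$-connected and strongly connected. Every automorphism of the undirected graph that fixes $A$, $B$ and $C$ is trivial.
\end{lem}

\begin{proof}
The first claim is immediate from the construction. Deleting $A$, $B$ and $C$ leaves a ladder formed by the $X_l$ and $Y_l$, and a path between $A$ and $B$; either may be empty. A nonempty ladder contains at least two vertices of degree $3$ in $\Gamma_\kappa$, and the path contains at most one. So an automorphism fixing $A$, $B$ and $C$ preserves each of them. It fixes the path pointwise. It also fixes $X_j$ and $Y_j$, and then the remaining rungs one at a time.
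\end{proof}

Let $D_0$ be a diagram with oriented dual graph $\Gamma_\kappa$, as in Lemma \ref{core}. We write black vertices with a superscript $+$ and white vertices with a superscript $-$. The trees at $A$, $B$ and $C$ are the single edges $A^+A^-$, $B^+B^-$ and $C^+C^-$, except that for odd $m_1$ there is one more leaf $u^+$ attached to $C^-$. The only possible matched pairs among these three trees are
\[
\{A^+,B^-\},\qquad\{B^+,C^-\},\qquad\{C^+,A^-\}.
\]

\subsection{The seed}
We add five matched pairs $a^\pm$, $b^\pm$, $c^\pm$, $x^\pm$, $y^\pm$, attached by the edges
\[
a^-A^+,\ a^+A^-,\quad b^-B^+,\ b^+B^-,\quad c^-C^+,\ c^+C^-,\quad x^+b^-,\ x^-B^+,\quad y^+c^-,\ y^-C^+ .
\]
We then join the three trees into one tree $T$ by the edges $e_1=B^+a^-$ and $e_2=B^+y^-$. The plane structure of $T$ is given by the following contour, in which the marked corners are underlined.
\[
\begin{array}{cccccccccc}
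0&1&2&3&4&5&6&7&8&9\\
\underline{x^+}&\underline{b^-}&B^+&\underline{x^-}&B^+&B^-&\underline{b^+}&\underline{B^-}&B^+&\underline{a^-}\\[6pt]
10&11&12&13&14&15&16&17&18&19\\
\underline{A^+}&A^-&\underline{a^+}&\underline{A^-}&A^+&a^-&\underline{B^+}&y^-&\underline{C^+}&\underline{C^-}\\[6pt]
20&21&22&23&24&25&26&27&28&29\\
\underline{c^+}&C^-&C^+&\underline{c^-}&\underline{y^+}&c^-&C^+&\underline{y^-}&B^+&b^-
\end{array}
\]
If $m_1$ is odd, the leaf $u^+$ sits in corner $21$. We call the result the \emph{seed} $D_1$, and we label the zero given by $T$ as $z_1$. It has order $14$ if $m_1$ is even and order $15$ if $m_1$ is odd.

Adding an arrow between existing nodes of $\Lambda$, or adding a node with an incoming and an outgoing arrow, preserves strong connectivity. So $D_1$ and all the intermediate stages are diagrams. They are clean by inspection. The only white leaf of $T$ is $x^-$, so $D_1$ has exactly one handle at $z_1$.

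\begin{lem}\label{seed}
There is a composition $\tau$ of two splitting residues and five handle residues such that $\tau[D_1]\doteq[D_0]$. The same identity holds after any relabelling of $z_2,\dots,z_n$ that preserves their orders.
\end{lem}

\begin{proof}
The spines that can join two corners of $T$ have their ends at the positions
\[
(0,3),\ (1,6),\ (7,10),\ (9,12),\ (13,18),\ (16,19),\ (20,23),\ (24,27).
\]
All these distances are $3$ or $5$. This remains true when $u^+$ is inserted.

The edge $e_2$ separates $T$ into a tree $M$ with $10$ vertices, which contains $B^+$, and a tree with $6$ vertices, or $7$ if $m_1$ is odd. Every other edge of $T$ cuts off from $B^+$ a strictly smaller number of vertices: at most $4$ if it lies in $M$, and at most $5$, or $6$ if $m_1$ is odd, if it does not. So $e_2$ is the only edge with its pair of sizes. The forbidden distance in Proposition \ref{split residue} is $11$, or $13$ if $m_1$ is odd. Hence $\sigma_{1,5}$, or $\sigma_{1,6}$ if $m_1$ is odd, deletes $e_2$.

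The edge $e_1$ separates $M$ into trees with $4$ and $6$ vertices. Every other edge of $M$ cuts off at most $3$ vertices from $B^+$. The spines with both ends in $M$ are among the first four in the list above, and their distances are still $3$ or $5$. The forbidden distance is $7$. So a second application of Proposition \ref{split residue}, with $a=3$, deletes $e_1$.

We now have three labelled trees, at $A$, $B$ and $C$. We remove the pair $a^\pm$ at $A$, the pairs $x^\pm$ and then $b^\pm$ at $B$, and the pairs $y^\pm$ and then $c^\pm$ at $C$. At the moment of its removal, each pair is the only handle at its zero, and it has type $1$. Five applications of Proposition \ref{handle residue} bring us to $D_0$. Nothing in this argument depends on the labels of the other zeros.
\end{proof}

\begin{prop}\label{large}
Suppose $k_1=\lfloor m_1/2\rfloor\geq8$. Then every non-hyperelliptic component $\cC$ of $\cH(\kappa)$ satisfies
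\[
t(\cC)\geq\Big\lfloor\frac{k_1-1}{2}\Big\rfloor\,\frac{(k_1-1)!}{7!}.
\]
\end{prop}

\begin{proof}
Start with the seed. At each zero $z_i$ with $i\geq2$, bubble handles of type $1$ until its order is $m_i$. At $z_1$, bubble handles of arbitrary types until its order is $m_1$. The successive numbers of choices are $8,9,\dots,k_1$.

We restrict the last handle at $z_1$ in two ways. Its type must be at least $2$, and if all $m_i$ are even, it must give the parity of $\cC$. At least $\lfloor(k_1-1)/2\rfloor$ types remain. Let $D_\beta$ be the diagram obtained from an allowed sequence of types $\beta$.

For an allowed sequence $\alpha$, let $\rho_\alpha$ be the following composition. Apply the handle residues at $z_1$ with the types $\alpha$ in reverse order, then the handle residues of type $1$ at the other zeros, then $\tau$, and finally $\rho_{\Gamma_\kappa}$. We claim that for $\pi\in S_\kappa$,
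\[
\rho_\alpha\big(\pi_*[D_\beta]\big)\neq0\iff\alpha=\beta\text{ and }\pi=1 .
\]

If $\pi$ moves $z_1$, then the zero labelled $z_1$ in $\pi D_\beta$ has no handle of type at least $2$, so the first residue vanishes. Suppose that $\pi$ fixes $z_1$. By Proposition \ref{handle residue}, the handle residues give zero unless $\alpha=\beta$, and in that case they give a nonzero multiple of $\pi_*[D_1]$. By Lemma \ref{seed}, the map $\tau$ takes this to a nonzero multiple of $\pi_*[D_0]$. By Proposition \ref{graph residue}, the last residue is nonzero exactly when $\pi\Gamma_\kappa=\Gamma_\kappa$. By Lemma \ref{rigid}, this means $\pi=1$.

The classes $\sum_\pi\pi_*[D_\beta]$ are therefore linearly independent. As in the proof of Proposition \ref{many}, they give independent classes in $B_N(\cC)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
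Fix $A\geq1$. It suffices to find $c_A>0$ such that $t(\cC)\geq c_AA^g$ for all large $g$, since we may then replace $A$ by $2A$.

Suppose $n\geq n_0$. We have $k!\geq A^ke^{-A}$ for all $k\geq0$. Also, $c^nn^{n/2}e^{-An}A^{-n/2}$ is bounded below by a positive constant $c_A'$ that does not depend on $n$. Since $\sum k_i+n/2\geq g-1$, Corollary \ref{many cor} gives
\[
t(\cC)\geq c_A'A^{\sum k_i+n/2}\geq c_A'A^{g-1}.
\]

Suppose $n<n_0$, and order the zeros so that $m_1$ is largest. Then $k_1\geq(g-1)/n_0-1$. The bound of Proposition \ref{large} is factorial in $k_1$, so it exceeds $A^g$ once $g$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremes}]
For the minimal stratum we have $k_1=g-1$, and the bound for each component is Proposition \ref{large}. For the whole stratum there is neither a relabelling nor a parity to control. So all $8\cdot9\cdots(g-1)$ sequences of types give independent classes. For $g=8$ this is the single class of the seed.

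For the principal stratum there are no handles to bubble and no parity. The proof of Proposition \ref{many} then uses only that the graphs are simple, $2$-connected and without automorphisms, and it gives one class for each isomorphism class. By \eqref{count} and the results quoted after it, for large $g$ the number of these is at least a constant multiple of
\[
\frac{(6g-6)!}{(3g-3)!\,2^{3g-3}\,6^{2g-2}\,(2g-2)!}.
\]
By Stirling's formula this is comparable to $(3/2)^g(g-2)!$, which exceeds any fixed multiple of $g!$ for large $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complexes}]
By Lemma \ref{projectivize}, $t(\cC)$ is the dimension of $\Gr^W_{2N-2}H^{N-1}(\mathbb P\cC)$. This group is isomorphic to the reduced homology in degree $N-2$ of the boundary complex of any normal crossing compactification of $\mathbb P\cC$; see \cite{cgp}. The last assertion follows from the homotopy equivalence $\mathcal I(\kappa)\simeq\cH(\kappa)$ of \cite{zykoski}.
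\end{proof}

\end{document}
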